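\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation}{Notation}
\newtheorem{question}{Question}[section]
\newcounter{claim}[theorem]
\newenvironment{claim}{\refstepcounter{claim}\par\medskip\noindent\textit{Claim~\theclaim:}\space}{\par}
\newenvironment{claimproof}{\par\noindent\textit{Proof:}\space}{\hfill$\blacksquare$\par\medskip}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\ad}{ad}
\newcommand{\F}{\mathbb F}
\newcommand{\AC}{\widetilde C}

\title{Irreducible Modules and Simple Lie Rings in Finite-Dimensional Theories}
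\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent In a finite-dimensional theory, every irreducible module over a Lie ring is, up to finite sections, trivial or linear over a definable field. Consequently, in every characteristic, an infinite definably simple Lie ring is a finite-dimensional Lie algebra over a definable field.
\end{abstract}

\section{Introduction}
In the 1970s, Cherlin and Zilber conjectured that infinite simple groups of finite Morley rank are algebraic. A similar question arises for \emph{Lie rings}, that is, Lie algebras over $\mathbb Z$. Here no field of scalars is given, and the problem is to find one. Characteristic $0$ was understood by Zilber \cite{Zilber} (see also \cite{Nesin}), and Rosengarten \cite{Rosengarten} analysed Morley rank at most $3$. Deloro and Tindzogho Ntsiri \cite{DT1} dealt with rank $4$ in characteristic other than $2$ and $3$. They conjectured that an infinite simple Lie ring of finite Morley rank and large characteristic is a Lie algebra over an algebraically closed field.

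They also asked what remains of the subject under weaker hypotheses \cite[Question 13]{DT1}. A natural setting is that of Wagner's \emph{finite-dimensional theories} \cite{Wagner}, in which interpretable sets have an integer dimension that is additive in fibrations and vanishes exactly on finite sets. These include the theories of finite Morley rank, the supersimple theories of finite SU-rank, and the o-minimal theories. Invitti \cite{InvLie} proposed extending the conjecture to this setting and proved a version of it in characteristic $0$. In positive characteristic he classified Lie rings of small dimension, assuming connectedness or NIP.

The extension is a problem of a different nature. There is no descending chain condition and there are no connected components, and definable fields need not be algebraically closed. For groups it is not even known whether SU-rank $1$ implies finite-by-abelian-by-finite (see \cite{InvEnd}). We solve the problem for Lie rings in every characteristic, using only the following consequence of the existence of a dimension.

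\begin{definition}\label{d:length}
The \emph{length} $\ell(G)$ of a definable abelian group $G$ is the supremum of the integers $n$ for which, in a saturated elementary extension, there are definable subgroups $G_0\le G_1\le\dots\le G_n$ of $G$ with every index $|G_{i+1}:G_i|$ infinite. The length of a ring or module is that of its additive group.
\end{definition}

In a finite-dimensional theory $\ell(G)\le\dim G$. Our main results hold in any theory:
\begin{enumerate}
\item An irreducible module of finite length over a Lie ring of finite length is either almost trivial or, up to a finite submodule and a finite index, a finite-dimensional linear representation over a definable field (Theorem \ref{t:linear}).
\item An infinite definably simple Lie ring of finite length is a finite-dimensional central simple Lie algebra over a definable perfect field (Theorem \ref{t:simple}).
\end{enumerate}
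In particular, a Lie ring of dimension $1$ is finite-by-abelian-by-finite. We also determine the classes of finite simple Lie rings whose ultraproducts are supersimple of finite rank, including characteristics $2$ and $3$, where simple Lie algebras have not been classified.

The closest precedents for the first result need either some commutativity or small rank. In finite Morley rank, \cite{DT2} linearises faithful irreducible modules when the Lie ring has an infinite abelian ideal and the characteristic exceeds the rank of the module, and also modules of rank $2$ in characteristic other than $2$ and $3$. Actions of abelian, nilpotent and soluble Lie rings in finite-dimensional theories are studied in \cite{InvLie}. The definable Schur lemmas of \cite{Deloro,InvEnd} start from an infinite ring commuting with the action, and our task is to prove that such a ring exists.

The plan of the proof is taken from the work of Ferrara, Invitti, Trombetti and Wagner on skew braces \cite{FITW}. They let one operation act on the other, count composition factors up to isogeny, and attach fields to the factors by Zilber's linearisation theorem. They then play the law relating the two operations against the rigidity of definable fields, and obtain ideals from homogeneous components \cite[Lemmas 3.3 and 3.5, Proposition 5.6]{FITW}. We do this with the Leibniz rule in place of skew distributivity. Three further steps are needed. Since no solubility is assumed, we must first find an infinite abelian group of operators (Proposition \ref{p:transcendental}). We must show that fields related by the Leibniz rule have a common finite extension (Lemma \ref{l:three}). Finally, a homogeneous component is not a submodule here, so we bound the submodule generated by its dual.

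\subsection{Layout of the paper}
Section \ref{sec:2} collects classical facts and the elementary theory of length. In Section \ref{sec:3} we construct a definable torus and decompose a module into its homogeneous components. Section \ref{sec:4} proves the linearisation theorem, which Section \ref{sec:5} applies to simple Lie rings. Section \ref{sec:6} discusses the hypotheses and raises two questions.

\section{Preliminaries}\label{sec:2}

\subsection{Lie rings}
A \emph{module} over a Lie ring $L$ is an abelian group $V$ with a Lie homomorphism $L\to\End(V)$. It is \emph{simple} if it has exactly two submodules. Its \emph{commutant} is the ring of additive endomorphisms commuting with $L$. The commutant of the adjoint module is the \emph{centroid} of $L$.

In an associative ring of prime characteristic $p$ we have $\ad(x^p)=(\ad x)^p$, and $(x+y)^p-x^p-y^p$ is a sum of iterated commutators in $x$ and $y$. The latter is \emph{Jacobson's formula} \cite[Chapter V]{JacLie}. We use two more classical results.

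\begin{theorem}[{Density theorem \cite[Chapter II]{JacRings}}]\label{t:density}
The commutant $E$ of a simple $L$-module $V$ is a division ring. If $v_1,\dots,v_m\in V$ are $E$-independent and $w_1,\dots,w_m\in V$, then some $u$ in the unital subring of $\End(V)$ generated by $L$ satisfies $uv_i=w_i$ for all $i$.
\end{theorem}

\begin{theorem}[{Chevalley--Warning \cite[Chapter I]{Serre}}]\label{t:CW}
Finitely many polynomials over $\F_p$ without constant term have a non-zero common root, provided that the number of variables exceeds the sum of their degrees.
\end{theorem}

\begin{notation}
Given a prime $p$, put $g_j=(X^{p^{j!}}-X)^{p^j}\in\F_p[X]$ for $j\ge1$. These polynomials are additive, $g_j$ divides $g_{j+1}$, and every non-zero polynomial over $\F_p$ divides some $g_j$.
\end{notation}

\subsection{Groups of finite length}
\noindent\textbf{Convention.} We work in a sufficiently saturated structure, and \emph{definable} means interpretable with parameters. Groups are abelian. Groups, rings and modules of finite length are understood to be definable, together with their operations and actions.\smallskip

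For subgroups $A,B$ of a group, we write $A\lesssim B$ if $|A:A\cap B|$ is finite, and $A\sim B$ if $A\lesssim B\lesssim A$. The first lemma is the numerical part of the Jordan--H\"older theorem up to isogeny (compare \cite[Lemma 3.3]{FITW}). We shall use it without comment.

\begin{lemma}
If $H\le G$ are definable groups, then $\ell(G)=\ell(H)+\ell(G/H)$, and $\ell(G)=0$ if and only if $G$ is finite. If $\ell(G)$ is finite, then every non-empty family of definable subgroups of $G$ has a finite sum $Y$ and a finite intersection $Y'$ such that $Y'\lesssim A\lesssim Y$ for all members $A$.
\end{lemma}
\begin{proof}
Chains in $H$ and in $G/H$ can be concatenated. Conversely, for $A\le B\le G$ we have $|B:A|=|B\cap H:A\cap H|\cdot|B+H:A+H|$. For the last assertion, take $Y$ of maximal and $Y'$ of minimal length.
\end{proof}

\begin{lemma}\label{l:fields}
Let $K$ be an infinite field of finite length. Then $K$ is perfect. A $K$-vector space of finite length is finite-dimensional, so all its subspaces are definable.
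\end{lemma}
\begin{proof}
A subspace of dimension $m$ is definable and has length at least $m$. In characteristic $p$ we have $\ell(K^p)=\ell(K)$. So $K/K^p$ is a finite vector space over the infinite field $K^p$, and is zero.
\end{proof}

The next two lemmas are familiar from the theory of almost centralisers \cite{Hempel,Wagner}. Part (ii) of the second is an argument of B.~H.~Neumann \cite{Neumann}. We include proofs because our hypotheses are different.

\begin{lemma}\label{l:uniform}
In a uniformly definable family of subgroups of a group $G$ of finite length, the finite members have bounded order, and the members of finite index have bounded index.
\end{lemma}
\begin{proof}
Suppose that the finite orders are unbounded, and let $n=\ell(G)+1$. For any $N$ we can choose successively finite members $H_1,\dots,H_n$ so that all indices in the chain $0\le H_1\le H_1+H_2\le\cdots\le H_1+\dots+H_n$ exceed $N$. By saturation there are members for which all these indices are infinite, a contradiction. For the second assertion use intersections instead of sums.
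\end{proof}

Let $(x,y)\mapsto xy$ be a definable biadditive map $X\times Y\to Z$, with $Z$ of finite length. By Lemma \ref{l:uniform}, the subgroups
$$\AC_X(Y)=\{x\in X:xY\text{ is finite}\}\quad\text{and}\quad\AC_Y(X)=\{y\in Y:Xy\text{ is finite}\}$$
are definable.

\begin{lemma}\label{l:almost}
In this situation the following hold.
\begin{enumerate}[(i)]
\item If $X$ and $Y$ have prime exponent, then $\AC_X(Y)$ has finite index in $X$ if and only if $\AC_Y(X)$ has finite index in $Y$.
\item If $\AC_X(Y)=X$ and $\AC_Y(X)=Y$, then $XY$ generates a finite group.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Suppose that $\AC_X(Y)$ has finite index and $\AC_Y(X)$ does not. Replacing $X$ by $\AC_X(Y)$ does not change $\AC_Y(X)$, so we may assume $|xY|\le n$ for all $x$. Choose a finite $Y_0\le Y$ with $|Y_0|>2n$ and $Y_0\cap\AC_Y(X)=0$. Then choose a finite $X_0\le X$ with $|X_0y|>2n$ for all non-zero $y\in Y_0$. Consider the proportion of pairs in $X_0\times Y_0$ with $xy=0$. Counted by $x$ it is at least $1/n$, and counted by $y$ it is less than $1/(2n)+1/(2n)$. This is a contradiction, and the converse is symmetric.

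(ii) Choose $x_0$ with $F=x_0Y=\{x_0y_1,\dots,x_0y_n\}$ of maximal order. The group $X_1$ of those $x$ with $xy_i=0$ for all $i$ has finite index in $X$. For $x\in X_1$ the group $(x_0+x)Y$ contains $F$, hence equals $F$, and so $xY\le F$. Each of the finitely many cosets of $X_1$ contributes one further finite group.
\end{proof}

We next adapt Jacobson's proof of Engel's theorem for weakly closed sets \cite[Chapter II]{JacLie}.

\begin{lemma}\label{l:engel}
Let $V$ be a group of finite length $n\ge1$, and $\mathcal N$ a set of definable endomorphisms of $V$ closed under negation and commutators. If every element of $\mathcal N$ has a power with finite image, then every product of $n$ elements of $\mathcal N$ has finite image.
\end{lemma}
\begin{proof}
Call $\mathcal M\subseteq\mathcal N$ \emph{small} if, for some $k$, all products of $k$ elements of $\mathcal M$ have finite image. In that case $k=n$ works. Indeed, put $V_0=V$, and let $V_j$ be a finite sum of images of products of $j$ elements of $\mathcal M$, of maximal length. Then $V_{j+1}\lesssim V_j$, and $V_j\sim V_{j+1}$ implies $V_{j+1}\sim V_{j+2}$. So $\ell(V_j)$ decreases strictly until it reaches $0$.

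By Zorn's lemma there is therefore a maximal small $\mathcal M\subseteq\mathcal N$ closed under negation and commutators. It contains all elements of $\mathcal N$ with finite image. Suppose $\mathcal M\ne\mathcal N$. For $x\in\mathcal N$ and $m_i\in\mathcal M$, the commutator $[m_1,[\dots,[m_{2n},x]\dots]]$ has finite image, so it lies in $\mathcal M$. Hence there is $x\in\mathcal N\setminus\mathcal M$ with $[m,x]\in\mathcal M$ for all $m\in\mathcal M$.

Consider a product of elements of $\mathcal M\cup\{\pm x\}$. If at least $n$ factors come from $\mathcal M$, the rule $mx=xm+[m,x]$ shows that it has finite image. If not, and the product is long enough, it contains a high power of $x$ and again has finite image. Thus $\mathcal M\cup\{\pm x\}$ is small, against maximality.
\end{proof}

Finally, we record a definable form of Schur's lemma (compare \cite{Deloro}).

\begin{lemma}\label{l:schur}
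Let $V$ be a simple module of finite length over a definable Lie ring $L$. Then its commutant $E$ is definable, of finite length. If $E$ is infinite, it has an infinite definable subfield, over which $V$ is finite-dimensional.
\end{lemma}
\begin{proof}
By saturation there is $N$ such that, for each $v_0\ne0$, every $v\in V$ is a sum of at most $N$ terms $\pm a_1\cdots a_kv_0$ with $a_i\in L$ and $0\le k\le N$. Fix $v_0$. For $e\in E$, the vector $ev$ is given by the same expression with $ev_0$ in place of $v_0$. The set of those $w\in V$ for which the substitution $v_0\mapsto w$ gives a well-defined element of $E$ is definable. So $E$ is definable and embeds in $V$.

Let $E$ be infinite. If some $e\in E^\times$ has infinite order, the centre of $C_E(e)$ is an infinite definable field. Otherwise $E$ is commutative by Jacobson's commutativity theorem \cite[Chapter X]{JacRings}. Now apply Lemma \ref{l:fields}.
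\end{proof}

\section{Tori and homogeneous components}\label{sec:3}
We shall see in Section \ref{sec:4} that the linearisation problem comes down to the following situation.

\begin{definition}\label{d:reduced}
A \emph{reduced pair} $(L,V)$ consists of an infinite group $V$ of prime exponent $p$ and a Lie ring $L\le\End(V)$, both of finite length, such that:
\begin{enumerate}[(R1)]
\item every non-zero definable submodule of $V$ has finite index;
\item $Lv$ is infinite for every non-zero $v\in V$;
\item $aV$ is infinite for every non-zero $a\in L$.
\end{enumerate}
\end{definition}

Throughout this section $(L,V)$ is a reduced pair. Let $D_i\le\End(V)$ be the additive group generated by the elements $a^{p^j}$ with $a\in L$ and $0\le j\le i$, and put $D_\infty=\bigcup_iD_i$.

\begin{lemma}\label{l:envelope}
\begin{enumerate}[(i)]
\item We have $[D_\infty,D_\infty]\subseteq L$, and $x^p\in D_{i+1}$ for $x\in D_i$. Each $D_i$ is definable, of finite length.
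\item Every non-zero element of $D_\infty$ has infinite image.
\item Let $J\le D_i$ be an infinite definable subgroup with $[L,J]\subseteq J$, and let $H\le V$ be infinite and definable. Then $\AC_J(H)$ has infinite index in $J$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The first assertion follows from $\ad(x^p)=(\ad x)^p$. By Jacobson's formula, $x\mapsto x^p$ is then additive on $D_\infty$ modulo $L$. This gives the second assertion and, by induction, shows that $a\mapsto a^{p^i}$ induces an epimorphism $L\to D_i/D_{i-1}$. So $D_i$ is the set of all $a_0+a_1^p+\dots+a_i^{p^i}$ with $a_j\in L$, and $\ell(D_i)\le(i+1)\ell(L)$.

(ii) If $xV$ is finite, then $[x,L]=0$ by (i) and (R3). So $xV$ is a finite submodule, which is zero by (R2).

(iii) The group $\AC_V(J)$ is a submodule, since $Jav\subseteq aJv+Jv$ for $a\in L$. It has infinite index by (ii) and Lemma \ref{l:almost}(i), so it is zero by (R1). Thus $\AC_H(J)=0$, and we apply Lemma \ref{l:almost}(i) again.
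\end{proof}

\begin{lemma}\label{l:bounded}
The lengths $\ell(D_i)$ are bounded.
\end{lemma}
\begin{proof}
Let $D_\infty$ act on $L$ by $\ad$. For a finite subset $X$ of $L\sqcup V$, let $I_X$ be the annihilator of $X$ in $D_\infty$. Among the finite intersections of groups $\ker x\le V$ with $x\in I_X$, choose one, $H_X$, of minimal length. Then $H_X\lesssim\ker x$ for all $x\in I_X$. Moreover $H_X$ contains $X\cap V$ and is invariant under $X\cap L$.

Suppose first that $H_X$ is always finite. Taking $X=\{a,v\}$, we find for all $a\in L$ and $v\in V$ some $j$ with $g_j(a)v=0$. By saturation one $j$ works for all pairs. Then $a^{p^{j!+j}}=a^{p^j}$ for all $a$, and the chain $(D_i)$ is stationary.

Otherwise choose $X$ so that $H=H_X$ has maximal length; then $H$ is infinite. For $a\in L$ we have $H\lesssim H_{X\cup\{a\}}$, so $H\sim H_{X\cup\{a\}}$ by maximality, and hence $aH\lesssim H$. It follows that $J=\AC_{D_i}(H)$ satisfies $[L,J]\subseteq J$. By Lemma \ref{l:envelope}(iii), $J$ is finite, and so is its subgroup $I_X\cap D_i$. But $D_i/(I_X\cap D_i)$ embeds definably in $(L\oplus V)^{|X|}$, which does not depend on $i$.
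\end{proof}

Fix $i_0$ such that $D:=D_{i_0}$ has finite index in $D_i$ for all $i\ge i_0$. As there are no connected components, $D$ need not be closed under $p$-th powers, and we cannot simply discard finite quotients. We use the Chevalley--Warning theorem to get around both difficulties.

\begin{proposition}\label{p:transcendental}
There is $d\in D$, transcendental over $\F_p$, with $d^{p^i}\in D$ for all $i$.
\end{proposition}
\begin{proof}
Let $Z$ be the set of $x\in D$ with $x^{p^i}\in D$ for all $i$, and suppose that all its elements are algebraic over $\F_p$. Since $Z$ is a countable intersection of definable sets, saturation gives $j$ with $g_j(x)=0$ for all $x\in Z$. Put $q=p^{j!}$. Then
\begin{equation}\label{e:ss}
(x^{p^j})^q=x^{p^j}\qquad\text{for all }x\in Z.
\end{equation}
Let $m$ be the length of the definable group $\F_q\otimes V$.

\begin{claim}
Among the finite subgroups of $D$ consisting of commuting elements $t$ with $t^q=t$, there is one, $Q$, of maximal order.
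\end{claim}
\begin{claimproof}
Such a group is simultaneously diagonalisable on $\F_q\otimes V$, and at most $m$ of its eigenspaces are infinite. An element vanishing on all of those has finite image, and is zero by Lemma \ref{l:envelope}(ii). So the order is at most $q^m$.
\end{claimproof}

Let $\mathcal W$ be the set of terms built from variables $x_1,\dots,x_m$ by means of sums, commutators, $p$-th powers, and the operations $\ad t$ for $t\in Q$.

\begin{claim}\label{c:CW}
There is $\bar a=(a_1,\dots,a_m)\in L^m$ such that $a_1\cdots a_mV$ is infinite and $w(\bar a)\in(D\setminus Q)\cup\{0\}$ for all $w\in\mathcal W$.
\end{claim}
\begin{claimproof}
By saturation it suffices to treat finitely many terms. Their values on $L^m$ lie in a single $D_i$, with $i\ge i_0$. A complement to $Q$ in $D$ has finite codimension in $D_i$, so it is cut out of $D_i$ by finitely many linear forms $\End(V)\to\F_p$. These need not be definable. Composing them with our terms, we obtain finitely many functions $P_s:L^m\to\F_p$ with $P_s(0)=0$, and it is enough to make all of them vanish. On finite-dimensional affine subspaces of $L^m$, each $P_s$ is a polynomial whose degree is bounded independently of the subspace.

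Suppose that $a_{k+1},\dots,a_m$ have been chosen so that $H=a_{k+1}\cdots a_mV$ is infinite and $P_s(0,\dots,0,a_{k+1},\dots,a_m)=0$ for all $s$. This holds initially, with $k=m$. By Lemma \ref{l:envelope}(iii) there are arbitrarily large finite subspaces of $L$ meeting $\AC_L(H)$ trivially. By Theorem \ref{t:CW}, one of them contains $a_k\ne0$ with $P_s(0,\dots,0,a_k,\dots,a_m)=0$ for all $s$. As $a_kH$ is infinite, the construction continues.
\end{claimproof}

Put $P=\{w(\bar a):w\in\mathcal W\}$. This is a Lie subring of $D$, closed under $p$-th powers and under $\ad Q$, with $P\cap Q=0$. In particular $P\subseteq Z$. If $x\in C_P(Q)$, then $x^{p^j}\in Q$ by \eqref{e:ss} and the maximality of $Q$, so $x^{p^j}=0$. By Lemma \ref{l:engel}, all products of $\ell(V)$ elements of $C_P(Q)$ have finite image. Hence every element of $\F_q\otimes C_P(Q)$ has a power with finite image on $\F_q\otimes V$.

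By Jacobson's formula $\F_q\otimes P$ is closed under $p$-th powers. It is the sum of the simultaneous eigenspaces of $\ad Q$, and the eigenspace for the eigenvalue $0$ is $\F_q\otimes C_P(Q)$. If $[t,y]=\mu y$, then $[t,y^p]=p\mu y^p=0$. So the union of these eigenspaces satisfies the hypotheses of Lemma \ref{l:engel} on $\F_q\otimes V$. Each $a_i$ is a sum of eigenvectors, and therefore $a_1\cdots a_m$ has finite image. This contradicts Claim \ref{c:CW}.
\end{proof}

Put $U=L\oplus V$. The group $D_\infty$ acts faithfully on $U$, by $\ad$ on the first summand, and this action respects commutators and $p$-th powers. We now linearise a commutative part of it. The construction of the field of fractions in Claim \ref{c:field} goes back to Zilber's theorem, in the form given in \cite{Wagner}.

\begin{proposition}\label{p:torus}
There are a definable group $T\le D_\infty$ of commuting endomorphisms and an element $d$ with $d^{p^j}\in T$ for all $j\ge0$, having the following properties. The unital subring of $\End(U)$ generated by $T$ is a product of fields
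$$R=K_0\times K_1\times\dots\times K_r.$$
If $\alpha_i:T\to K_i$ are the projections and $U=U_0\oplus\dots\oplus U_r$ is the corresponding decomposition, then:
\begin{enumerate}[(i)]
\item $K_0=\F_p$ and $\alpha_0=0$, this factor being omitted if $U_0=0$;
\item for $i\ge1$, the field $K_i$ has finite length and acts definably on $U_i$, and $\alpha_i(d)$ is transcendental over $\F_p$;
\item $V\cap U_1\ne0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Take $d$ from Proposition \ref{p:transcendental}, and let $T_1$ be the centre of $C_D(d)$. It is definable and commutative, and contains all additive polynomials in $d$. In particular it contains $t_j=g_j(d)$.

\begin{claim}
For large $j$ we have $U=\ker t_j\oplus t_jU$, and every non-zero polynomial in $d$ is bijective on $t_jU$.
\end{claim}
\begin{claimproof}
The groups $t_jU$ decrease and the groups $\ker t_j$ increase, and their lengths are constant from some $j_0$ on. They belong to uniformly definable families indexed by $T_1$. By Lemma \ref{l:uniform}, applied in $t_{j_0}U$ and in $U/\ker t_{j_0}$, both chains become stationary. Every non-zero polynomial divides some $g_k$. So for large $j$ and all $0\ne g\in\F_p[X]$, the map $g(d)t_j$ has the same kernel and image as $t_j$. Thus $g(d)$ is bijective on $t_jU$, and the case $g=g_j$ gives the decomposition.
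\end{claimproof}

Fix such a $j$, and put $U_0=\ker t_j$, $U_+=t_jU$ and $T_2=\{t\in T_1:tU_0=0\}$. Replace $d$ by $t_j$. Then all $d^{p^i}$ lie in $T_2$, the group $U_+$ is a vector space over $\F_p(d)$, and $V\cap U_+\ne0$. Let $R_2\le\End(U_+)$ be the unital ring generated by $T_2$. Choose a maximal chain of definable $T_2$-invariant $\F_p(d)$-subspaces of $U_+$. Its factors are infinite, so there are at most $\ell(U)$ of them.

\begin{claim}\label{c:field}
For each factor $X$, the image $R_X$ of $R_2$ in $\End(X)$ is a field of finite length. It is covered by a uniformly definable family of elements of $R_2$.
\end{claim}
\begin{claimproof}
By maximality of the chain, every non-zero element of $R_X$ is bijective. So $R_X$ has a field of fractions $K\le\End(X)$, and evaluation at a non-zero vector embeds $K$ in $X$. Among the definable subgroups $r_1T_2+\dots+r_kT_2$ of $R_X$, with $r_i\in R_X$, there is therefore one, $Y$, of maximal length. It is infinite, because the image of $T_2$ contains all $d^{p^i}$.

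For $0\ne\kappa\in R_X$ we have $\kappa Y\lesssim Y$, and hence $\kappa Y\sim Y$. The same then holds for all $\kappa\in K^\times$. In particular every element of $K$ is a quotient of two elements of $Y$, so $K$ is definable, of finite length.

Apply Lemma \ref{l:almost}(i) to the multiplication $K\times Y\to K/Y$. It gives $0\ne y\in Y$ such that $Ky=K$ is finite modulo $Y$. Thus $K/R_X$ is a finite module over the infinite ring $R_X$, and is killed by some $\kappa\ne0$. Hence $K=\kappa K\subseteq R_X$. The last assertion holds because $R_X$ is a finite union of cosets of $Y$.
\end{claimproof}

Let $I$ be the ideal of elements of $R_2$ acting as zero on all factors, and choose $e$ with $p^e\ge\ell(U)$. Then $I^{p^e}=0$. By the Chinese remainder theorem, $R_2/I$ is a product of some of the fields $R_X$. Put $T=\{t^{p^e}:t\in T_2\}$ and replace $d$ by $d^{p^e}$. The endomorphism $x\mapsto x^{p^e}$ of $R_2$ has kernel $I$, and its image is the unital ring $R_+$ generated by $T$ on $U_+$. So $R_+=K_1\times\dots\times K_r$ is a product of fields. They are definable and act definably, by Claim \ref{c:field}, and (ii) follows.

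The non-unital ring generated by $T$ kills $U_0$. On $U_+$ it induces an ideal of $R_+$ containing the unit $d$, and so all of $R_+$. This gives the stated form of $R$, and we obtain (iii) by renumbering.
\end{proof}

\begin{notation}
We call $T$ a \emph{torus}, and $L_i=L\cap U_i$ and $V_i=V\cap U_i$ the \emph{homogeneous components} of $L$ and $V$. Since $R$ preserves $L$ and $V$, these are the direct sums of their components. Put $L_+=\bigoplus_{i\ge1}L_i$ and $V_+=\bigoplus_{i\ge1}V_i$. The elements of $L_0$ commute with $T$, so they preserve all components. For $i\ge1$, the spaces $L_i$ and $V_i$ are finite-dimensional over the perfect field $K_i$, by Lemma \ref{l:fields}.
\end{notation}

\section{Irreducible modules of finite length}\label{sec:4}
In the first two lemmas $(L,V)$ is still a reduced pair, with the notation just introduced. We begin by finding a module that is simple in the abstract sense.

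\begin{lemma}\label{l:least}
There is a definable simple submodule of finite index in $V$, and it contains $V_+$.
\end{lemma}
\begin{proof}
Since $T$ lies in the associative ring generated by $L$, all submodules are $R$-invariant. For $v\in V_0$ and $t\in T$ we have $t(av)=[t,a]v$. So $a\mapsto av$ is $R$-linear, and $L_+V_0\subseteq V_+$. The group $\{v\in V_0:L_+v=0\}$ is a definable submodule of infinite index, hence zero. It follows that every non-zero submodule $W$ has $W_+:=W\cap V_+\ne0$.

Let $\pi_0:V\to V_0$ be the projection, and let $W'$ be the group generated by $W_+$ and $\pi_0(L_+W_+)$. It is contained in $W$ and invariant under $L_0$. It is also invariant under $L_+$, because $L_+W_+\subseteq W_++\pi_0(L_+W_+)$ and $L_+(W\cap V_0)\subseteq W_+$. By Lemma \ref{l:fields}, $W_+$ is definable and generated over $R$ by finitely many vectors $w_1,\dots,w_m$. The identity $\pi_0(a(tw))=-\pi_0([t,a]w)$, for $t\in T$, shows that
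$$W'=W_++\pi_0(L_+w_1)+\dots+\pi_0(L_+w_m).$$
So $W'$ is definable, and has finite index by (R1). As the fields $K_i$ with $i\ge1$ are infinite, this forces $W_+=V_+$. Thus $W'$ does not depend on $W$, and is the least non-zero submodule of $V$.
\end{proof}

Next we compare the fields $K_i$. From now on tensor products are taken over $\F_p$. The commutative ring $R\otimes R\otimes R$ acts on biadditive maps $g:L\times V\to V$ by
$$\big((r_1\otimes r_2\otimes r_3)g\big)(a,v)=r_3\,g(r_1a,r_2v).$$
Let $f(a,v)=av$ and $S=(R\otimes R\otimes R)/\Ann(f)$. The Leibniz rule $[t,a]v+a(tv)=t(av)$ says that
\begin{equation}\label{e:leibniz}
t\otimes1\otimes1+1\otimes t\otimes1=1\otimes1\otimes t\quad\text{in }S,\text{ for all }t\in T.
\end{equation}
We have $S=\prod_{i,j,k}S_{ijk}$, where $S_{ijk}$ is the image of $K_i\otimes K_j\otimes K_k$. A priori $S$ is not definable.

\begin{lemma}\label{l:three}
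The ring $S_{ijk}$ is finite-dimensional over each of the fields $K_i$, $K_j$, $K_k$ whose index is not $0$.
\end{lemma}
\begin{proof}
Assume $S_{ijk}\ne0$. Let $A$, $B$, $C$ be the copies of $K_i$, $K_j$, $K_k$ in $S_{ijk}$, and let $\alpha$, $\beta$, $\gamma$ be the maps from $T$ to them. Each field is generated as a unital ring by the image of $T$, and $\alpha+\beta=\gamma$ by \eqref{e:leibniz}. So any two of the fields generate $S_{ijk}$. If one index is $0$, the other two fields coincide with $S_{ijk}$ and we are done. Assume therefore that no index is $0$.

A finite sum of subgroups of the form $As$, $Bs$ or $Cs$, with $s\in S_{ijk}$, is a quotient of a finite product of copies of $A$, $B$ and $C$. The kernel is definable, since vanishing is tested by evaluation on $f$. So such sums are definable groups of finite length, and inclusions between them are definable. All the groups below lie in such sums.

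Put $x=\alpha(d)$ and $y=\beta(d)=\gamma(d)-x$.

\begin{claim}
$x$ is algebraic over $C$.
\end{claim}
\begin{claimproof}
Otherwise $C[x]=C[y]$ is a polynomial ring. The group $W=\gamma(T)$ is infinite, definable, and contained in $C\cap(A+B)$. Fix $m>\ell(B)$ and put
$$W_m=W+yW+\dots+y^{m-1}W,\qquad A_m=A+yA+\dots+y^{m-1}A.$$
The first sum is direct, so $\ell(W_m)\ge m$. Since $yB\subseteq B$, we have $W_m\le A_m+B$. Hence $H=W_m\cap A_m$ is infinite. Its elements are polynomials in $x$ over $C$ of degree less than $m$, so the sum
$$H+x^mH+x^{2m}H+\cdots$$
is direct, with infinite summands. But $xA_m\subseteq A_m$, so this sum lies in $A_m$, which has finite length. This is a contradiction.
\end{claimproof}

Thus $C[x]$ is finite-dimensional over $C$. A non-zero element of $A'=A\cap C[x]$ is not a zero divisor in $C[x]$, so it is invertible there. Hence $A'$ is a definable subfield of $A$, and it is infinite because it contains $x$. Much as in \cite[Lemma 3.5]{FITW}, such a subfield must be large: by Lemma \ref{l:fields}, $A=a_1A'+\dots+a_nA'$ for some $a_l\in A$. Therefore
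$$S_{ijk}=a_1C[x]+\dots+a_nC[x].$$
So $S_{ijk}$ has finite length, and is finite-dimensional over all three fields.
\end{proof}

A definable $L$-module $V$ is \emph{irreducible} if it is infinite and each definable submodule is finite or of finite index. If $V$ has finite length, then $\AC_V(L)$ is a definable submodule, because $Lav\subseteq aLv+Lv$. We call $V$ \emph{almost trivial} if $\AC_V(L)$ has finite index.

\begin{theorem}\label{t:linear}
Let $L$ be a Lie ring and $V$ an irreducible $L$-module, both of finite length. Suppose that $V$ is not almost trivial. Then there are definable submodules $V'\le V''$, with $V'$ and $V/V''$ finite, such that $V''/V'$ is simple. Moreover $V''/V'$ is definably a finite-dimensional vector space over an infinite definable field, and $L$ acts on it linearly.
\end{theorem}
\begin{proof}
The submodule $V'=\AC_V(L)$ is finite. After factoring it out, (R2) holds. Then there are no non-zero finite submodules, so (R1) holds too. Both properties pass to definable submodules of finite index. By Lemma \ref{l:schur}, it suffices to find a definable simple submodule of finite index whose commutant is infinite.

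\begin{claim}
We may assume that $(L,V)$ is a reduced pair.
\end{claim}
\begin{claimproof}
Suppose that $V$ is torsion-free, and let $v\ne0$. For a prime $p$, the group $p^kLv=L(p^kv)$ has the same length as $Lv$, so its index $|Lv:pLv|^k$ is finite. This index is bounded by Lemma \ref{l:uniform}, and so $Lv$ is divisible. The submodule generated by $Lv$ is the sum of the divisible definable groups $a_1\cdots a_kLv$, and hence equals a finite subsum. It is thus definable, divisible and of finite index, and so independent of $v$. Therefore it is simple. Its commutant contains $\mathbb Q$, and we are done in this case.

Otherwise $\{v:pv=0\}$ is non-zero for some prime $p$. It has finite index, and we replace $V$ by it and $L$ by its image in $\End(V)$. The group $J=\AC_L(V)$ is a definable ideal. By Lemma \ref{l:almost}, the submodule $\AC_V(J)$ has finite index, and $J\AC_V(J)$ generates a finite submodule, which must be zero. So $(L/J,\AC_V(J))$ is a reduced pair.
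\end{claimproof}

Let $\Omega$ be an algebraic closure of $K_1$. A \emph{weight} is a unital ring homomorphism $R\to\Omega$. It is determined by its restriction to $T$, and we call it \emph{zero} if that restriction is zero. The Frobenius map of $\Omega\otimes R$ is surjective, since all the fields involved are perfect. So every finite-dimensional quotient algebra of $\Omega\otimes R$ is reduced. Hence every finite-dimensional $\Omega\otimes R$-module is the direct sum of its weight spaces.

Let $V^*=\Hom_{\F_p}(V,\Omega)$, on which $\End(V)$ acts on the right by composition. For a weight $\chi$, put
$$V^*_\chi=\{\phi\in V^*:\phi r=\chi(r)\phi\text{ for all }r\in R\}.$$
If $\chi$ factors through $K_i$ with $i\ge1$, then $V_\chi^*$ is the space of $\chi$-semilinear forms on $V_i$, which is finite-dimensional. If $\chi$ is zero, the elements of $V^*_\chi$ vanish on $V_+$.

Let $\chi_1$ be the weight $R\to K_1\subseteq\Omega$, and put $\Phi=V^*_{\chi_1}\ne0$. The Lie algebra $\bar L=\Omega\otimes L$ acts $\Omega$-linearly on $V^*$ on the right. Put
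$$N=\{a\in\bar L:\Phi a\subseteq\Phi\}.$$

\begin{claim}\label{c:N}
$\bar L/N$ is a finite-dimensional $\Omega\otimes R$-module, and none of its weights is zero.
\end{claim}
\begin{claimproof}
The subspace $N$ is invariant under $\ad T$, hence under $R$. It contains $\Omega\otimes L_0$, which gives the second assertion.

Let $e_1$ be the identity of $K_1$. By Lemma \ref{l:three}, the ring $\prod_{i,j}S_{ij1}$ has a finite basis $s_1,\dots,s_m$ over $K_1$, acting through the third factor. Take $\phi\in\Phi$, $a\in L$ and $r\in R$, and write $r\otimes1\otimes e_1=\sum_lc_ls_l$ in $S$, with $c_l\in K_1$. Then
$$\phi\big((ra)v\big)=\sum_lc_l\,\phi\big((s_lf)(a,v)\big)\qquad\text{for all }v\in V.$$
So the forms $\phi\circ(ra)$ with $r\in R$ span a finite-dimensional space. Since $\Phi$ is finite-dimensional and $L_+$ is finitely generated over $R$, the space $\Psi_1$ spanned by $\Phi$ and $\Phi\bar L$ is finite-dimensional. Finally, $\bar L/N$ embeds in $\Hom_\Omega(\Phi,\Psi_1/\Phi)$.
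\end{claimproof}

Let $\Psi_k$ be the span of all $\phi a_1\cdots a_j$ with $\phi\in\Phi$, $a_i\in\bar L$ and $0\le j\le k$. Put $\Psi=\bigcup_k\Psi_k$.

\begin{claim}\label{c:Psi}
For $k\ge1$, the space $\Psi_k$ is a finite-dimensional $\Omega\otimes R$-module, and $\Psi_{k-1}N\subseteq\Psi_{k-1}$.
\end{claim}
\begin{claimproof}
The space $\Psi_k$ is $T$-invariant because $\Phi$ is and $[T,L]\subseteq L$. As in the Poincar\'e--Birkhoff--Witt theorem, the multilinear map
$$(\phi,a_1,\dots,a_k)\mapsto\phi a_1\cdots a_k+\Psi_{k-1}$$
is symmetric in the $a_i$. It vanishes when $a_1\in N$, and hence when any $a_i$ lies in $N$. So $\Psi_k/\Psi_{k-1}$ is spanned by the values of a multilinear map on $\Phi\times(\bar L/N)^k$, and is finite-dimensional. Taking $i=k$ gives the last assertion.
\end{claimproof}

\begin{claim}\label{c:finite}
Only finitely many weights occur in $\Psi$.
\end{claim}
\begin{claimproof}
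Let $\chi$ occur in $\Psi_k$ but not in $\Psi_{k-1}$, where $k\ge1$. Let $\pi$ be the projection of $\Psi_k$ onto its $\chi$-weight space; it vanishes on $\Psi_{k-1}$. There is a vector $\psi\in\Psi_{k-1}$, of some weight $\chi'$, such that the linear map $h(a)=\pi(\psi a)$ is non-zero on $\bar L$. By Claim \ref{c:Psi}, $h$ vanishes on $N$. For $t\in T$ we have
$$h([t,a])=\pi(\psi ta-\psi at)=\big(\chi'(t)-\chi(t)\big)h(a).$$
So $h$ is non-zero on exactly one weight space of $\bar L/N$. If $\lambda$ is its weight, then $h(ra)=\lambda(r)h(a)$ for all $r\in R$.

Let $\sum r_1\otimes r_2\otimes r_3\in\Ann(f)$. For each $a\in L$ we then have $\sum r_3\circ(r_1a)\circ r_2=0$ in $\End(V)$. Composing with $\psi$ and applying $\pi$, we get
$$\Big(\sum\lambda(r_1)\chi(r_2)\chi'(r_3)\Big)h(a)=0.$$
Hence $(\lambda,\chi,\chi')$ defines a ring homomorphism $S\to\Omega$.

By Claim \ref{c:N} there are finitely many possibilities for $\lambda$, and each factors through some $K_i$ with $i\ge1$. By Lemma \ref{l:three}, the ring $\prod_{j,l}S_{ijl}$ is finite-dimensional over $K_i$, acting through the first factor. So $\lambda$ extends to only finitely many homomorphisms $S\to\Omega$. Thus $\chi$ lies in a finite set that does not depend on $k$.
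\end{claimproof}

By Claim \ref{c:finite}, the restrictions to $V_+$ of the elements of $\Psi$ form a space of finite dimension $n$ over $\Omega$. Let $W\supseteq V_+$ be the simple submodule given by Lemma \ref{l:least}, and let $E$ be its commutant. Choose $\phi\in\Phi$ and $w\in V_1$ with $\phi(w)\ne0$.

Suppose that $v_1,\dots,v_m\in V_+$ are $E$-independent. By Theorem \ref{t:density} there are $u_1,\dots,u_m$ in the unital ring generated by $L$ with $u_iv_j=\delta_{ij}w$. The forms $\phi u_i$ lie in $\Psi$, and their restrictions to $V_+$ are independent over $\Omega$. So $m\le n$. The infinite group $V_+$ therefore lies in a finite-dimensional $E$-subspace of $W$, and $E$ is infinite.
\end{proof}

\section{Simple Lie rings of finite length}\label{sec:5}
A definable Lie ring $L$ is \emph{definably simple} if it is non-abelian and its only definable ideals are $0$ and $L$.

\begin{theorem}\label{t:simple}
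Let $L$ be an infinite definably simple Lie ring of finite length, in a structure which need not be saturated. Then $L$ is simple, its centroid $K$ is an infinite definable perfect field, and $L$ is a finite-dimensional Lie algebra over $K$.
\end{theorem}
\begin{proof}
Assume first that the structure is saturated. If $\AC_L(L)=L$, then the ideal $[L,L]$ is finite by Lemma \ref{l:almost}(ii), hence zero, which is excluded. So $\AC_L(L)=0$, and Theorem \ref{t:linear} applies to the adjoint module. By definable simplicity $V'=0$ and $V''=L$. Thus $L$ is simple and its centroid $K$ is infinite.

For $e,e'\in K$ we have $e[a,b]=[a,eb]=[ea,b]$, and so $ee'[a,b]=[ea,e'b]=e'e[a,b]$. As $L=[L,L]$, the division ring $K$ is commutative, and the bracket is $K$-bilinear. The remaining assertions follow from Lemmas \ref{l:schur} and \ref{l:fields}.

In general, definable simplicity passes to a saturated elementary extension. There the proof of Lemma \ref{l:schur} shows that simplicity follows from a single first-order sentence, and defines the centroid from any non-zero element in every model of that sentence. So the conclusion passes back to the original structure.
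\end{proof}

\begin{corollary}
An infinite definably simple Lie ring in a finite-dimensional theory is a finite-dimensional central simple Lie algebra over a definable perfect field $K$. In characteristic $p>3$ it is a $K$-form of a simple Lie algebra of classical, Cartan or Melikian type.
\end{corollary}
\begin{proof}
The first assertion is a special case of Theorem \ref{t:simple}. A central simple algebra remains simple over the algebraic closure \cite[Chapter X]{JacLie}. Over an algebraically closed field of characteristic $p>3$, every finite-dimensional simple Lie algebra has one of the three types \cite{PS}.
\end{proof}

If the theory has finite Morley rank, then $K$ is algebraically closed by Macintyre's theorem \cite{Macintyre}, and the corollary reduces to the statement conjectured in \cite{DT1}. The next result is a Lie analogue of Reineke's theorem on minimal groups \cite{Reineke}.

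\begin{corollary}
Every infinite Lie ring $L$ of finite length has an infinite definable subring $H$ with $[H,H]$ finite. If $\ell(L)=1$, then $H$ can be chosen to be an ideal of finite index.
\end{corollary}
\begin{proof}
If some $a\in L$ has infinite additive order, take the centre of $C_L(a)$. Otherwise $L$ has finite exponent by saturation, so it has an infinite definable subring of prime exponent. Let $G$ be such a subring of minimal length. Its adjoint module is irreducible. If $\AC_G(G)$ has finite index, it is the required subring, by Lemma \ref{l:almost}(ii). If not, Theorem \ref{t:linear} gives definable ideals $G'\le G''$ of $G$ such that $G'$ is finite and $G''/G'$ is a non-zero Lie algebra over an infinite definable field. We then take for $H$ the preimage of a line.

If $\ell(L)=1$, then $H$ has finite index, so $H\le\AC_L(L)$. Hence $\AC_L(L)$ is an ideal of finite index, and its derived ideal is finite by Lemma \ref{l:almost}(ii).
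\end{proof}

\begin{corollary}
For a class $\mathcal C$ of finite non-abelian simple Lie rings, the following are equivalent:
\begin{enumerate}[(i)]
\item The members of $\mathcal C$ have bounded dimension over their centroids.
\item Every ultraproduct of members of $\mathcal C$ is supersimple of finite SU-rank.
\item Every ultraproduct of members of $\mathcal C$ has finite length.
\end{enumerate}
\end{corollary}
\begin{proof}
Under (i), an ultraproduct is definable, by means of structure constants, in a finite or pseudofinite field. Such a field is supersimple of SU-rank at most $1$ (see \cite{WagnerBook}), so (ii) holds. Since length is bounded by SU-rank, (ii) implies (iii).

Assume (iii), and suppose that (i) fails. Take a non-principal ultraproduct of a sequence in $\mathcal C$ whose dimensions tend to infinity. It is infinite, and definably simple by \L o\'s's theorem. By Theorem \ref{t:simple} it is a Lie algebra of some finite dimension $m$ over a definable field, and the same is then true of almost all the factors. Their fields embed in their centroids, so their dimensions over the centroids are at most $m$, a contradiction.
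\end{proof}

\section{Conclusion and future work}\label{sec:6}
Theorem \ref{t:simple} depends on the Jacobi identity. An algebraically closed field of characteristic $p$ with the product $x\cdot y=x^py$ is a simple non-associative ring of length $1$, and its centroid is only $\F_p$.

\smallskip

Finite length cannot be replaced by $\omega$-stability either. Let $F$ be a differentially closed field of characteristic $0$, with the bracket $[x,y]=xy'-x'y$. For $x\ne0$ we have $[x,y]=x^2(y/x)'$, so $[x,F]=F$ and this Lie ring is simple. An element $e$ of its centroid satisfies $e(1)'=e[1,1]=0$ and $e(y')=[e(1),y]=e(1)y'$. So the centroid is the field of constants, over which $F$ has infinite dimension. This example is specific to characteristic $0$, which suggests the first question.

\begin{question}
Is an infinite definably simple Lie ring of positive characteristic, in a supersimple theory of arbitrary rank, finite-dimensional over a definable field?
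\end{question}

Our comparison of fields rests on the additive relation \eqref{e:leibniz}, and we know of no substitute for it when a group acts instead of a Lie ring. Linearisation problems for groups are surveyed, in finite Morley rank, in \cite{BD}.

\begin{question}
For which groups definable in finite-dimensional theories does the analogue of Theorem \ref{t:linear} hold?
\end{question}

\end{document}
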